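\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hX}{\widehat X}
\newcommand{\e}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Riesz transform on surfaces]{Riesz transform on surfaces of non-positive curvature and Muckenhoupt weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all $p$ for which the Riesz transform is bounded in $L^p$ on a complete surface of finite topological type whose curvature is non-positive outside a compact set. This answers Strichartz's question for such surfaces, in particular for all Cartan--Hadamard surfaces. The answer is a Muckenhoupt condition on the conformal factor together with a restriction on the ends.
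\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper is about $L^p$ estimates for the Riesz transform $R=d(-\Delta)^{-1/2}$ of a complete Riemannian manifold $M$, that is, about the inequality
$$
\|du\|_{L^p(M)}\le C\|(-\Delta)^{1/2}u\|_{L^p(M)} .
$$
For $p=2$ the two norms are equal. In 1983 Strichartz \cite{Str} asked on which non-compact manifolds, and for which $p$, the inequality is true.

For $1<p<2$ it is always true. This conjecture of Coulhon and Duong was recently proved by Chen, Jiang, Li and Li \cite{CJLL}. For $p>2$ the answer depends on the geometry. The inequality holds if the Ricci curvature is non-negative \cite{Ba}, and on Cartan--Hadamard manifolds with a spectral gap and with bounds on the curvature and its derivatives \cite{Lo}. It fails on the connected sum of two planes \cite{CD}. The exact range of $p$ is known when the ends follow a model, such as a Euclidean space or a cone \cite{Li,CCH,GH}; see also \cite{Ca}, where the curvature is assumed to decay quadratically.

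There are general criteria as well, in terms of gradient estimates for the heat semigroup or for harmonic functions. See \cite{ACDH,AC,Ji} for doubling manifolds, and \cite{CDLY,He} for recent progress. Such a criterion still leaves an analytic estimate to be checked on the given manifold. As far as we know, even for Cartan--Hadamard surfaces no necessary and sufficient condition in terms of the metric was available.

These surfaces are our model case, so let us describe the result for them first. A Cartan--Hadamard surface is a complete simply connected surface with Gauss curvature $K\le0$. It is isometric to the plane or to the unit disc with a metric $\rho|dz|^2$. Let $2<p<\infty$. In the case of the plane we prove that $R$ is bounded in $L^p$ if and only if
\begin{equation}\label{e0}
(p-2)\int_M|K|\,dm<4\pi ,
\end{equation}
where $m$ is the Riemannian area. In the case of the disc, $R$ is bounded in $L^p$ if and only if $\rho^{1-p/2}$ is a Muckenhoupt $A_p$ weight in the disc. The curvature may be unbounded, and no doubling condition, Poincar\'e inequality or spectral gap is assumed.

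We treat in the same way all complete surfaces of finite topological type with $K\le0$ outside a compact set. Complete minimal surfaces give another large family of examples. For instance, $R$ is bounded on Enneper's surface exactly for $1<p<3$, and on the helicoid exactly for $1<p\le2$. A second theorem replaces the curvature assumption by a Euclidean upper bound for the heat kernel. We say nothing about surfaces of infinite type or about higher dimensions.

\section{Riesz transform on surfaces: definitions and main results}

\subsection{Basic definitions}
Throughout, $M$ is a smooth, connected, oriented, complete, non-compact Riemannian surface of finite topological type. All functions and forms are real, and
$$
2<p<\infty,\qquad q=p/(p-1).
$$
We write $\|\cdot\|_r$ for the $L^r(M)$ norm of a function or of a $1$-form. Constants implied in $\lesssim$ and $\approx$ may depend on $M$ and $p$.

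Put $\Lambda=(-\Delta)^{1/2}$. Its domain is $W^{1,2}(M)$, and $\|\Lambda u\|_2=\|du\|_2$. The Riesz transform is the partial isometry with $R\Lambda u=du$ and $R=0$ on $\ker\Lambda$. Thus $R^*du=\Lambda u$. An operator defined on $L^2$ is called bounded in $L^r$ if it satisfies the $L^r$ estimate on $L^2\cap L^r$.

Outside a compact set $M$ consists of finitely many \emph{ends}. By the uniformization theorem each end can be written as a cylinder
$$
E=[0,T)\times\T,\qquad \T=\R/2\pi\Z,\qquad\text{with metric}\quad e^{2\phi}(ds^2+d\theta^2).
$$
The end is \emph{hyperbolic} if $T<\infty$ and \emph{parabolic} if $T=\infty$. On a parabolic end we set
$$
Z_s=[s,s+1]\times\T,\qquad h(s)=\frac1{2\pi}\int_s^{s+1}\!\!\int_\T\phi(t,\theta)\,d\theta\,dt .
$$

If $K\le0$ on a parabolic end, then $\phi$ is subharmonic and $h$ is convex. We call
$$
\alpha=\lim_{s\to\infty}h'(s)
$$
the \emph{aperture} of the end. By the Gauss--Bonnet formula, $2\pi\alpha$ is the total geodesic curvature of the curve $s=0$ plus $\int_E|K|\,dm$. A flat cone of angle $2\pi\alpha$ has aperture $\alpha$, while cylinders and cusps have aperture $0$. Completeness forces $0\le\alpha\le\infty$; see Lemma \ref{l-curv}.

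\subsection{Surfaces of non-positive curvature}
Here is our first main result.

\begin{thm}\label{t-main}
Let $K\le0$ outside a compact subset of $M$. Then $R$ is bounded in $L^p$ if and only if the following two conditions hold:
\begin{enumerate}
\item On every hyperbolic end $E$
$$
\sup_{Q}\Bigl(\frac1{\ell^2}\int_Qe^{(2-p)\phi}\,ds\,d\theta\Bigr)^{1/p}
\Bigl(\frac1{\ell^2}\int_Qe^{(2-q)\phi}\,ds\,d\theta\Bigr)^{1/q}<\infty ,
$$
where $Q\subset E$ runs over the coordinate squares of side $\ell\le1$.
\item If some parabolic end has aperture $\alpha>0$, then $\alpha<p/(p-2)$, and all other ends are parabolic of aperture $0$.
\end{enumerate}
\end{thm}

For a Cartan--Hadamard surface conformal to $\C$ we have $2\pi\alpha=2\pi+\int|K|\,dm$, and condition (2) becomes \eqref{e0}. Enneper's surface and the helicoid are of this kind, with $\int|K|\,dm$ equal to $4\pi$ and $\infty$ respectively.

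\begin{rem}
Condition (1) is easy to check in examples. Take an end with metric $dr^2+\psi(r)^2d\theta^2$, where $\psi$ is convex and increasing and $\int^\infty dr/\psi<\infty$. Then $e^{(2-q)\phi}=\psi^{2-q}$ is a decreasing function $w$ of the variable $y=T-s=\int_r^\infty dt/\psi(t)$. Condition (1) for the squares of side $2y$ adjacent to $s=T$ gives $\int_0^yw\lesssim yw(y)$. Conversely, for a decreasing weight this inequality is the $A_1$ condition, which implies (1). So (1) says that
$$
\int_r^\infty\Bigl(\frac{\psi(r)}{\psi(t)}\Bigr)^{1/(p-1)}dt\le C\int_r^\infty\frac{\psi(r)}{\psi(t)}\,dt .
$$
For $\psi=r^a$, $a>1$, this holds if and only if $p<a+1$. For $\psi=r\log^2r$ it holds for no $p>2$.
\end{rem}

\subsection{Surfaces with a Euclidean heat kernel bound}
For the second result, and for all the proofs, we compactify $M$. Add the circle $s=T$ to each hyperbolic end. Add a point to each parabolic end, using $z=e^{-s-i\theta}$ as a coordinate there. We get a compact Riemann surface $X$, possibly with boundary. Let $\hX$ be the double of $X$ if $\partial X\ne\varnothing$, and let $\hX=X$ otherwise. Fix a smooth conformal metric $g_0$ on $\hX$, symmetric with respect to $\partial X$. The metric of $M$ is then $\rho g_0$, and we extend $\rho$ to $\hX$ by reflection.

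From now on distances, discs $B=B(x,r)$, areas $|S|=\int_SdA$, averages $\La f\Ra_S$ and lengths $|\omega|$ of covectors all refer to $g_0$. Put
$$
w_r=\rho^{1-r/2},\qquad \rho_S=\exp\La\log\rho\Ra_S,\qquad \delta(x)=\operatorname{dist}(x,\hX\setminus M).
$$
A disc $B(x,r)$ is called \emph{interior} if $r\le\delta(x)/10$. Two conditions will be used throughout:
\begin{align}
\tag{A}\label{A}
&\La w_p\Ra_B^{1/p}\La w_q\Ra_B^{1/q}\le C&&\text{for all discs }B\subset\hX,\\
\tag{L}\label{L}
&\La\rho\Ra_B\le C\rho_B&&\text{for all interior discs }B.
\end{align}
Since $w_q=w_p^{1-q}$, condition \eqref{A} means that $w_p\in A_p$. Condition \eqref{L} is a local $A_\infty$ condition on $\rho$.

\begin{thm}\label{t-heat}
Suppose that the kernel of $e^{t\Delta}$ is bounded by $C/t$ for all $t>0$. Then $R$ is bounded in $L^p$ if and only if \eqref{A} and \eqref{L} hold and either $M$ has only one end or all its ends are hyperbolic.
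\end{thm}

There is no assumption on the curvature here.

\begin{rem}
In both theorems the conditions amount to \eqref{A} together with requirements that do not involve $p$ (see Lemma \ref{l-curv}). Condition \eqref{A} is self-improving. So on these surfaces boundedness of $R$ in $L^p$, $p>2$, implies boundedness in $L^{p+\e}$ for some $\e>0$.
\end{rem}

\section{Tame surfaces}

Both theorems will be deduced from one criterion, Theorem \ref{t-tame}, for a class of surfaces which we call tame.

\subsection{The idea and the definition}
For a $1$-form $\omega$ we have
\begin{equation}\label{e-norm}
\|\omega\|_r^r=\int_X|\omega|^rw_r\,dA .
\end{equation}
In particular the $L^2$ inner product $(\omega,\omega')$ of forms does not depend on $\rho$. Neither does the operator $\Pi=RR^*$, which is the orthogonal projection onto the closure of $dC_c^\infty(M)$. So an $L^p$ estimate for $\Pi$ is a weighted estimate for one fixed singular integral on a compact surface. This is the source of \eqref{A}. Weights of the form $\rho^{1-p/2}$, with $\rho$ a Jacobian, appear for the same reason in the study of Beltrami operators \cite{AIS} and of Bergman projections \cite{Hed}.

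To get back from $\Pi$ to $R$ one needs the reverse inequality $\|\Lambda v\|_q\lesssim\|dv\|_q$. This way of splitting the problem is due to Auscher and Coulhon \cite{AC}. The reverse inequality is needed for functions $v$ that are smooth on $X$, and these need not vanish at the parabolic ends. We can handle it if $m$ behaves like a doubling measure on interior discs, and if each parabolic end either opens up at a definite rate or does not open up at all.

\begin{dfn}
A parabolic end is \emph{expanding} if there are $c,C>0$ such that
$$
h(s+t)\ge h(s)+ct-C\qquad\text{for all }s,t\ge0 .
$$
It is \emph{narrow} if $h$ is non-increasing and $\phi(s,\theta)\le h(s)+C$. The surface $M$ is \emph{tame} if it satisfies \eqref{L} and each of its parabolic ends is expanding or narrow.
\end{dfn}

We will use the following standard consequences of \eqref{A}, see \cite[Chapter V]{St}.
\begin{enumerate}
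\item[(a)] The uncentered Hardy--Littlewood maximal operator $\cM$ of $\hX$ and all Calder\'on--Zygmund operators on $\hX$ are bounded in $L^q(w_q)$.
\item[(b)] For small $\e>0$ we have $w_p^{1+\e}\in A_p$ and $w_q^{1+\e}\in A_q$. Hence \eqref{A} remains true with some $p_0>p$ in place of $p$.
\item[(c)] $\log\rho\in BMO$. If $S\subset B$ and $|S|\gtrsim|B|$, then $\rho_S\approx\rho_B$ and $\La w_r\Ra_S\approx\rho_B^{1-r/2}$ for $r=p,q$.
\end{enumerate}
On a parabolic end $\delta\approx e^{-s}$, $dA\approx e^{-2s}ds\,d\theta$ and $\rho\approx e^{2s+2\phi}$. So (c) shows that $|h(s)-h(t)|\lesssim1$ for $|s-t|\le1$, and that
\begin{equation}\label{e-zone}
\rho_{Z_s}\approx e^{2s+2h(s)},\qquad w_r(Z_s):=\int_{Z_s}w_r\,dA\approx e^{-rs+(2-r)h(s)},\quad r=p,q.
\end{equation}

\subsection{From the Riesz transform to the Muckenhoupt condition}\label{s-A}
The semigroup $P_t=e^{-t\Lambda}$ preserves positivity and is contractive in every $L^r(M)$. The same is therefore true of $\lambda(\Lambda+\lambda)^{-1}$, $\lambda>0$.

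The next theorem is from \cite{CJLL}. Its proof rests on an obstacle problem, an idea introduced in $\R^n$ by Ouyang, Spector and Stockdale (see the references in \cite{CJLL}). Since the result is recent, we include a short version of the argument.

\begin{thm}[Chen--Jiang--Li--Li]\label{t-CJLL}
The operator $R$ is of weak type $(1,1)$, and hence is bounded in $L^q$.
\end{thm}

\begin{proof}
Let $0\le f\in L^1\cap L^2$, let $\lambda,\e>0$, and put $\Lambda_\e=\Lambda+\e$. The map
$$
u\mapsto(\Lambda_\e+n)^{-1}\bigl(f+(nu-\lambda)_+\bigr)
$$
is a strict contraction of the positive cone of $L^1\cap L^2$. Its fixed point $u_n$ satisfies $\Lambda_\e u_n=f-f_n$, where $f_n=\min(nu_n,\lambda)$. From
$$
(n+\e)\|u_n\|_1\le\|f\|_1+n\|u_n\|_1-\|f_n\|_1
$$
we get $\|f_n\|_1\le\|f\|_1$. Hence $\|f_n\|_2^2\le\lambda\|f\|_1$ and $m\{u_n\ge\lambda/n\}\le\|f\|_1/\lambda$.

Along a subsequence, $f_n\to f_\infty$ weakly in $L^2$. Then $u_n\to u=\Lambda_\e^{-1}(f-f_\infty)$ weakly in $W^{1,2}$ and, by Rellich's theorem, a.e.\ along a further subsequence. By Fatou's lemma $m\{u\ne0\}\le\|f\|_1/\lambda$. Almost everywhere on $\{u=0\}$ we have $du=0$, so $d\Lambda_\e^{-1}f=d\Lambda_\e^{-1}f_\infty$ there. By Chebyshev's inequality, the Riemannian length of $d\Lambda_\e^{-1}f$ exceeds $\lambda$ on a set of measure at most $2\|f\|_1/\lambda$. It remains to let $\e\to0$ and to interpolate with $L^2$.
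\end{proof}

Next we describe $\Pi$. Points have zero capacity, so the range of $\Pi$ consists of all $dv$ with $v\in W^{1,2}(X,g_0)$, $v|_{\partial X}=0$. Consequently
\begin{equation}\label{e-Pi}
\Pi\omega=dv,\qquad v(x)=\bigl(\omega,d\,\Gamma(x,\cdot)\bigr).
\end{equation}
Here $\Gamma$ is the Green function $\widehat\Gamma$ of the closed surface $\hX$, normalized to have mean zero, if $\partial X=\varnothing$. Otherwise $\Gamma(x,y)=\widehat\Gamma(x,y)-\widehat\Gamma(x,y^*)$, where $y^*$ is the reflection of $y$. If $\omega$ is smooth and compactly supported in $M$, then $v$ is smooth on $X$.

The projection onto exact forms on $\hX$ is a pseudodifferential operator of order zero, and $\Pi$ is obtained from it by odd reflection. So by (a) and \eqref{e-norm},
\begin{equation}\label{e-Piq}
\text{\eqref{A} implies that $\Pi$ is bounded in $L^q$.}
\end{equation}

\begin{lm}\label{l-A}
If $R$ is bounded in $L^p$, then \eqref{A} holds.
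\end{lm}

\begin{proof}
By Theorem \ref{t-CJLL} the operator $R^*$ is bounded in $L^p$, and so is $\Pi=RR^*$.

Near any point of $X$ choose a conformal coordinate $z=z_1+iz_2$. At a point of $\partial X$ choose it so that the reflection is $z\mapsto\bar z$. Then $\Gamma(z,\zeta)$ is the sum of $-\frac1{2\pi}\log|z-\zeta|$, of a smooth function and, at a boundary point, of $\frac1{2\pi}\log|z-\bar\zeta|$. The last term is annihilated by $\partial_z\partial_\zeta$. Therefore, uniformly up to the boundary,
$$
k(z,\zeta):=(\partial_{z_1}\partial_{\zeta_1}-\partial_{z_2}\partial_{\zeta_2})\Gamma=4\operatorname{Re}\partial_z\partial_\zeta\Gamma
=-\frac1\pi\operatorname{Re}\frac1{(z-\zeta)^2}+O(1).
$$
By \eqref{e-Pi}, off the diagonal $k$ is the kernel of the difference of the two diagonal entries of $\Pi$. This difference is bounded in $L^p(w_p)$ in the chart.

Let $Q\subset X$ be a coordinate square of small side $\ell$, and let $Q'=Q+10\ell$. Then $-k\gtrsim\ell^{-2}$ on $Q'\times Q$ and on $Q\times Q'$. Testing on $w_q\chi_S$, where $S\subset Q\cap M$ is compact, we get
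$$
\bigl(\ell^{-2}w_q(S)\bigr)^pw_p(Q')\lesssim\int_Sw_q^pw_p\,dA=w_q(S).
$$
Thus $\La w_p\Ra_{Q'}^{1/p}\La w_q\Ra_Q^{1/q}\lesssim1$, and the same holds with $Q$ and $Q'$ interchanged. Multiply the two inequalities. Since $\La w_p\Ra_{Q'}^{1/p}\La w_q\Ra_{Q'}^{1/q}\ge1$ by H\"older's inequality, we obtain $\La w_p\Ra_{Q}^{1/p}\La w_q\Ra_{Q}^{1/q}\lesssim1$.

By symmetry and compactness this gives \eqref{A} for all small discs of $\hX$. In particular $w_p$ and $w_q$ are integrable, which gives \eqref{A} for the large ones.
\end{proof}

\subsection{From the geometric assumptions to tameness}
We start with non-positive curvature. The representation \eqref{e-huber} below is classical, see \cite{Hu}. We derive it from the following fact \cite[Lemma 9.6]{Os}: if $f$ is holomorphic and has no zeros in a punctured neighborhood of $0$, and $\int|f|\,|dz|=\infty$ along every path tending to $0$, then $f$ has at most a pole at $0$.

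\begin{lm}\label{l-curv}
Let $K\le0$ outside a compact set. Then all apertures are non-negative. Condition \eqref{A} holds if and only if condition \textup{(1)} of Theorem \ref{t-main} holds and all apertures are less than $p/(p-2)$. In that case $M$ is tame, and a parabolic end is narrow if its aperture is $0$ and expanding otherwise.
\end{lm}

\begin{proof}
We choose the ends so that $K\le0$ on them. Condition \eqref{A} can be checked near each point of $X$ separately. Near a point of $M$ it is trivial. Near $\partial X$ it is condition (1), because $\rho\approx e^{2\phi}$ on a hyperbolic end. So consider a parabolic end of aperture $\alpha$, with the coordinate $z=e^{-s-i\theta}$.

If \eqref{A} holds, then $w_q^{1+\e}$ is integrable by (b). Jensen's inequality on each $Z_k$ gives
$$
\sum_k\exp\bigl((1+\e)(2-q)(k+h(k))-2k\bigr)<\infty .
$$
Since $h(k)/k\to\alpha$, we get $(2-q)(1+\alpha)<2$, that is, $\alpha<p/(p-2)$.

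Now assume only that $\alpha<\infty$. Then the Riesz measure of $\phi$ is finite. Let $\kappa$ be its restriction to $\{0<|z|<\eta\}$, where $\eta<1/2$, and let $V(z)=\int\log|z-\zeta|\,d\kappa(\zeta)$. In this punctured disc $V\le0$ and $\phi-V$ is harmonic. So $\phi-V=-c\log|z|+\operatorname{Re}\Phi$, where $\Phi$ is holomorphic in the punctured disc. For an integer $N\ge c+1$ the length element of $M$ satisfies
$$
e^\phi|dz|/|z|\le|z^{-N}e^{\Phi}|\,|dz| .
$$
By completeness and the fact quoted above, $e^\Phi$ has at most a pole at $0$. Then $\Phi'$ has at most a simple pole, with residue zero, and so $\Phi$ is holomorphic at $0$. The circular means of $V$ are $o(\log(1/|z|))$, because $\kappa$ has no mass at $0$. Hence $c=\alpha$, and
\begin{equation}\label{e-huber}
\phi=-\alpha\log|z|+V+O(1),\qquad z\to0 .
\end{equation}
If $\alpha<0$, the radii would have finite length. So $\alpha\ge0$.

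By \eqref{e-huber}, near $0$ we have $w_p\approx|z|^\gamma e^{(2-p)V}$ with $\gamma=(p-2)(1+\alpha)$. Let $\alpha<p/(p-2)$, so that $0<\gamma<2(p-1)$. Choose $t\in(0,1)$ so small that $|z|^{\gamma/(1-t)}\in A_p$. The $BMO$ norm of $V$ is at most a constant times the mass of $\kappa$, which tends to $0$ with $\eta$. For small $\eta$ the John--Nirenberg inequality gives $e^{(2-p)V/t}\in A_p$. By H\"older's inequality, $w_p$ satisfies the $A_p$ condition near $0$. This proves the equivalence.

Finally, assume \eqref{A}. If $\Delta_0$ and $K_0$ are the Laplacian and the curvature of $g_0$, then $\Delta_0\log\rho=2K_0-2K\rho\ge-C$ on $M$. So in each chart of a finite atlas of $\hX$ the weight $w_q$ is comparable, on the part lying in $M$, to a subharmonic function. Hence $w_q(x)\lesssim\La w_q\Ra_{B(x,r)}$ for every interior disc $B(x,r)$. By (c) this implies
$$
\sup_B\rho\lesssim\rho_B\qquad\text{for all interior discs }B .
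$$
This gives \eqref{L}. Together with \eqref{e-zone} it also gives $\phi(s,\theta)\le h(s)+C$ on each parabolic end. Since $h$ is convex, the end is narrow if $\alpha=0$ and expanding if $\alpha>0$.
\end{proof}

\begin{lm}\label{l-heat}
Suppose that the kernel of $e^{t\Delta}$ is bounded by $C/t$.
\begin{enumerate}
\item If $R$ is bounded in $L^p$, then \eqref{L} holds.
\item If \eqref{A} and \eqref{L} hold, then every parabolic end is expanding.
\end{enumerate}
\end{lm}

\begin{proof}
By subordination, $\|P_tu\|_\infty\lesssim t^{-2}\|u\|_1$, and so $\|P_tu\|_2\lesssim t^{-1}\|u\|_1$.

Let us prove (1). We have \eqref{A} by Lemma \ref{l-A}, and $\|\Lambda v\|_q=\|R^*dv\|_q\lesssim\|dv\|_q$ by duality. Let $B$ be a disc of radius $r$ with $\overline{2B}\subset M$. Take a Lipschitz function $v$ with $\chi_B\le v\le\chi_{2B}$ and $|dv|\le1/r$. For a suitable $t\approx m(2B)^{1/2}$ we have $P_tv\le1/2$, and therefore
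$$
m(B)\lesssim\|v-P_tv\|_q^q\le t^q\|\Lambda v\|_q^q\lesssim m(2B)^{q/2}r^{-q}w_q(2B).
$$
Put $\Theta(B)=\La\rho\Ra_B/\rho_B$. By (c) the last inequality says that $\Theta(B)\lesssim\Theta(2B)^{q/2}$. Cover $2B$ by a bounded number of discs of radius $r/2$ centered in $2B$. By (c) again, one of them, $B'$, satisfies
$$
\Theta(B)\le C_1\Theta(B')^{q/2},
$$
where $C_1\ge1$ does not depend on $B$. Start from an interior disc $B=B(x,r)$ and iterate. The doubles of all the discs obtained lie in $B(x,6r)$, where $\rho$ is uniformly continuous and bounded away from $0$. So $\Theta\to1$ along this sequence of discs. As $q<2$, we get $\Theta(B)\le C_1^{2/(2-q)}$, which is \eqref{L}.

Now we prove (2). For a compactly supported Lipschitz function $u$ we have $\|u\|_2\le\|P_tu\|_2+t\|du\|_2$. Taking for $t$ a large multiple of $m\{u\ne0\}^{1/2}$, we get the Faber--Krahn inequality
$$
\|u\|_2^2\lesssim m\{u\ne0\}\,\|du\|_2^2 .
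$$
On a parabolic end let $m_i=m\{iN\le s\le(i+1)N\}$. Apply the inequality to the piecewise linear function of $s$ which equals $1$ on $[iN,(i+1)N]$ and $0$ outside $[(i-1)N,(i+2)N]$. Its Dirichlet integral is $4\pi/N$. So for a fixed large $N$
$$
m_{i-1}+m_{i+1}\ge3m_i,\qquad i\ge1 .
$$
If the sequence $m_i$ were decreasing, this would give $m_i\le m_{i-1}/2$ for all $i$. Then $\iint e^\phi\,ds\,d\theta\lesssim\sum m_i^{1/2}<\infty$, and some ray $\theta=\mathrm{const}$ would have finite length, contrary to completeness. So $m_i\ge m_{i-1}$ for some $i$, and then $m_{j+1}\ge2m_j$ for all $j\ge i$. By \eqref{L}, (c) and \eqref{e-zone} we have $m_j\approx e^{2h(s)}$ for $jN\le s\le(j+1)N$. Hence the end is expanding.
\end{proof}

\subsection{The criterion for tame surfaces}

\begin{thm}\label{t-tame}
Let $M$ be tame. Then $R$ is bounded in $L^p$ if and only if \eqref{A} holds and
\begin{equation}\tag{E}\label{E}
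\text{if $M$ has an expanding end, then all its other ends are narrow.}
\end{equation}
\end{thm}

Theorem \ref{t-main} follows at once. Indeed, by Lemmas \ref{l-A} and \ref{l-curv}, each side of the equivalence in that theorem implies \eqref{A}. Under \eqref{A} the surface is tame, condition (1) holds, and \eqref{E} is equivalent to condition (2). Theorem \ref{t-heat} follows in the same way from Lemmas \ref{l-A} and \ref{l-heat}, since in that case there are no narrow ends.

\section{Proof of Theorem \ref{t-tame}}

In view of Lemma \ref{l-A}, we assume in this section that $M$ is tame and that \eqref{A} holds.

\subsection{Necessity of the condition on the ends}
Obstructions of this kind are familiar from \cite{CCH,Ca}. Suppose that $R$ is bounded in $L^p$ and that \eqref{E} fails. Let $a\in X$ be the point added to an expanding end. If $\partial X\ne\varnothing$, put $\gamma=\Gamma(a,\cdot)$. Otherwise there is a second expanding end, with added point $b$, and we put $\gamma=\Gamma(a,\cdot)-\Gamma(b,\cdot)$.

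The function $\gamma$ is harmonic in $M$. Its differential is bounded away from the poles, and $|d\gamma|\lesssim e^s$ on an end containing a pole. On such an end \eqref{e-zone} gives
$$
\sum_ke^{pk}w_p(Z_k)\approx\sum_ke^{(2-p)h(k)}<\infty .
$$
So $\|d\gamma\|_p<\infty$. It follows that
\begin{equation}\label{e-orth}
(du,d\gamma)=0\qquad\text{if }u\in W^{1,2}(M),\quad\|u\|_q+\|du\|_q<\infty .
\end{equation}
Indeed, this holds for compactly supported $u$. In general, multiply $u$ by compactly supported cutoff functions which tend to $1$ and whose Riemannian gradients tend to $0$ uniformly. They exist because $M$ is complete.

Let $v\in C^\infty(X)$ be equal to $1$ near $a$ and to $0$ on all other ends. Then $dv$ has compact support in $M$, and $\Pi dv=dv$. The function $f=R^*dv$ belongs to $L^2\cap L^q$, since $R^*$ is bounded in $L^q$. Put $u_\e=(\Lambda+\e)^{-1}f\in L^q$. The forms $du_\e=R(f-\e u_\e)$ are bounded in $L^q$ by Theorem \ref{t-CJLL}. As $\e\to0$ they converge to $Rf=dv$ in $L^2$, and hence weakly in $L^q$. So \eqref{e-orth} gives $(dv,d\gamma)=0$. But $(dv,d\gamma)=1$ by the defining property of the Green function. This contradiction proves \eqref{E}.

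\subsection{A truncation lemma}
Following Auscher and Coulhon \cite{AC}, we estimate $\Lambda v$ through a Calder\'on--Zygmund decomposition of $v$. We have no heat kernel bounds with which to treat the bad part, and we use instead the following form of Kato's inequality. If $b\in W^{1,2}(M)$ vanishes outside a set $U$ of finite measure, then
\begin{equation}\label{e-kato}
\|\Lambda b\|_1\le2\,m(U)^{1/2}\|db\|_2 .
\end{equation}
To see this, note that $\|P_tb\|_1\le\|b\|_1$ implies
$$
\int_{M\setminus U}|P_tb|\,dm\le\int_U\bigl(|b|-|P_tb|\bigr)dm\le\int_U|b-P_tb|\,dm .
$$
So $\|b-P_tb\|_1\le2m(U)^{1/2}\|b-P_tb\|_2$. Divide by $t$ and let $t\to0$.

\begin{lm}\label{l-trunc}
Let $v\in W^{1,2}(M)$, let $\mu$ be a measure on $M$, and let $H\ge0$ be a bounded function in $L^q(\mu)$. Assume that $|dv|^2dA\le H^2d\mu$, and that $m\le C_0\mu$ on $\{H>0\}$. Assume also that for each $\lambda>0$ there is $v_\lambda\in W^{1,2}(M)$ such that
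\begin{equation}\label{e-trunc}
v_\lambda=v\text{ outside }U_\lambda:=\{H>\lambda\},\qquad\int_{U_\lambda}|dv_\lambda|^2dA\le C_0\lambda^2\mu(U_\lambda).
\end{equation}
Then $\|\Lambda v\|_q\le C(C_0,q)\|H\|_{L^q(\mu)}$.
\end{lm}

\begin{proof}
Put $\mu_k=\mu(U_{2^k})$ and $b_k=v_{2^{k+1}}-v_{2^k}$ for $k\in\Z$. Since $dv_\lambda=dv$ a.e.\ outside $U_\lambda$,
$$
\|dv_{2^k}\|_2^2\lesssim\sum_{j\le k}4^j\mu_j,\qquad\|db_k\|_2^2\lesssim4^k\mu_k .
$$
The function $b_k$ vanishes outside $U_{2^k}$, so $\|\Lambda b_k\|_1\lesssim2^k\mu_k$ by \eqref{e-kato}. As $H$ is bounded, $v=v_{2^k}+\sum_{j\ge k}b_j$ with finitely many non-zero terms. By Chebyshev's inequality,
$$
m\{|\Lambda v|>2^k\}\lesssim4^{-k}\sum_{j\le k}4^j\mu_j+2^{-k}\sum_{j\ge k}2^j\mu_j .
$$
Multiply by $2^{kq}$ and sum over $k$. Since $1<q<2$, the result is at most a constant times $\sum_j2^{jq}\mu_j\approx\int H^qd\mu$.
\end{proof}

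\subsection{Functions vanishing at infinity}
The first application of Lemma \ref{l-trunc} uses a Whitney decomposition with a Hardy term, as in \cite{ABHR}. The Hardy term is what allows us to work with interior discs only.

\begin{lm}\label{l-whit}
Let $v\in C^\infty(M)$, and suppose that $F=|dv|+|v|/\delta$ is bounded. Then $\|R^*dv\|_q\lesssim\|F\|_{L^q(w_q)}$.
\end{lm}

\begin{proof}
Take $\xi_n\in C_c^\infty(M)$ with $0\le\xi_n\le1$, $\xi_n=1$ on $\{\delta>1/n\}$ and $|d\xi_n|\lesssim1/\delta$. Then $|d(\xi_nv)|\lesssim F$ and $d(\xi_nv)\to dv$ in $L^2$. By Fatou's lemma we may therefore assume that $v$ has compact support, so that $R^*dv=\Lambda v$.

Put $f=F\rho^{-1/2}$; then $\|f\|_q=\|F\|_{L^q(w_q)}$. Take $p_0$ from (b), and let $q_0<q$ be its conjugate exponent. On interior discs $\La\rho\Ra_B\approx\rho_B$ by \eqref{L}. Together with (c) this shows that concentric interior discs of comparable radii have comparable measure $m$. It also gives, for every interior disc $B$,
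\begin{equation}\label{e-avg}
\La F\Ra_B\le\La F^{q_0}w_{q_0}\Ra_B^{1/q_0}\La w_{p_0}\Ra_B^{1/p_0}
\lesssim\La\rho\Ra_B^{1/2}\Bigl(\frac1{m(B)}\int_Bf^{q_0}dm\Bigr)^{1/q_0}.
\end{equation}
Let $H(x)$ be the supremum of the last factor over the discs $B\ni x$ such that $5B$ is interior. The function $H$ is bounded, lower semicontinuous and compactly supported in $M$. We have $H\ge f$, so $|dv|^2dA\le H^2dm$. By the Vitali covering lemma and interpolation, $\|H\|_q\lesssim\|f\|_q$. So it suffices to construct $v_\lambda$ satisfying \eqref{e-trunc} with $\mu=m$.

Let $U=\{H>\lambda\}$. Take a Whitney covering of $U$ by discs $B_i=B(x_i,r_i)$, $r_i=\operatorname{dist}(x_i,\hX\setminus U)/10$, such that the discs $2B_i$ have bounded overlap. Let $\eta_i\in C_c^\infty(2B_i)$ be a partition of unity on $U$ with $|d\eta_i|\lesssim1/r_i$. Call $j$ a \emph{neighbor} of $i$ if $2B_j$ meets $2B_i$. In that case $\frac23r_i\le r_j\le\frac32r_i$, the distance between the centers is at most $5r_i$, and $2B_j\subset B_i^*:=11B_i$. Call $i$ \emph{small} if $r_i\le10^{-4}\delta(x_i)$. Put $c_i=\La v\Ra_{2B_i}$ if $i$ is small and $c_i=0$ otherwise, and define
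$$
v_\lambda=v-\sum_i(v-c_i)\eta_i .
$$
We have $\int_{2B_i}|v-c_i|^2dA\lesssim r_i^2\int_{2B_i}F^2dA$. For small $i$ this is the Poincar\'e inequality for $g_0$. For the other $i$ it holds because $\delta\lesssim r_i$ on $2B_i$. So the series converges in $W^{1,2}(M)$. Clearly $v_\lambda=v$ outside $U$, and $v_\lambda=\sum c_j\eta_j$ on $U$.

If $i$ has no small neighbor, then $v_\lambda=0$ on $B_i$. Suppose it has one. Then $r_i\le2\cdot10^{-4}\delta(x_i)$, so $5B_i^*$ is interior. Since $B_i^*$ contains a point outside $U$, inequality \eqref{e-avg} gives $\La F\Ra_{B_i^*}\lesssim\lambda\La\rho\Ra_{B_i^*}^{1/2}$. For every neighbor $j$ of $i$,
$$
|c_j-\La v\Ra_{B_i^*}|\lesssim r_i\La F\Ra_{B_i^*} .
$$
Again, this is the Poincar\'e inequality if $j$ is small, and it follows from $\delta\lesssim r_i$ on $B_i^*$ if $j$ is not. Since $\sum d\eta_j=0$ on $U$, we get $|dv_\lambda|\lesssim\La F\Ra_{B_i^*}$ on $B_i$. Therefore
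$$
\int_{B_i}|dv_\lambda|^2dA\lesssim\lambda^2m(B_i^*)\lesssim\lambda^2m(B_i).
$$
Summing over $i$ we obtain \eqref{e-trunc}.
\end{proof}

\subsection{Radial functions on a narrow end}
On a narrow end we must allow functions that do not vanish at infinity. Here the area of the end may decay very fast, so the truncation has to be one-sided.

\begin{lm}\label{l-rad}
Let $y=y(s)$ be a bounded smooth function on a narrow end, with $y=0$ for $s\le1$ and $\int|y'|^2ds<\infty$. Extend it to $M$ by zero. Then
$$
\|R^*dy\|_q^q\lesssim\int_0^\infty|y'(s)|^qe^{(2-q)h(s)}ds .
$$
\end{lm}

\begin{proof}
Use the variable $\tau=\int_0^se^{h}$. It ranges over $[0,\infty)$, because $e^\phi\lesssim e^h$ and $M$ is complete. The function $\psi(\tau)=e^{h(s)}$ is non-increasing. Let $\mu$ be the measure $\psi\,d\tau\,d\theta=e^{2h}ds\,d\theta$ on the end, so that $m\lesssim\mu$ there. With $\dot y=dy/d\tau$ we have
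$$
|dy|^2dA=\dot y^2d\mu,\qquad\int|y'|^qe^{(2-q)h}ds=\int|\dot y|^q\psi\,d\tau .
$$
We may assume that the last integral is finite. Let $\xi\in C_c^\infty(\R)$ be equal to $1$ near $0$. Since $y$ and $\psi$ are bounded, the derivative of $y\,\xi(\tau/N)$ tends to $\dot y$ in $L^r(\psi\,d\tau)$, $r=q,2$, as $N\to\infty$. So we may assume that $y$ has compact support, and then $R^*dy=\Lambda y$.

Define $H=0$ outside the end, and on the end put
$$
H(\tau)=\sup_{0\le t<\tau}\frac1{\tau-t}\int_t^\tau|\dot y| \ \ge\ |\dot y(\tau)| .
$$
Only the values of $\dot y$ to the left of $\tau$ enter here. So the maximal theorem gives $\int_0^bH^qd\tau\lesssim\int_0^b|\dot y|^qd\tau$ for all $b\le\infty$. Since $\psi$ is non-increasing, it follows that $\int H^q\psi\,d\tau\lesssim\int|\dot y|^q\psi\,d\tau$.

The set $\{H>\lambda\}$ is open and relatively compact in $(0,\infty)$. If $(a,b)$ is one of its components, then $H(b)\le\lambda$, and so $|y(b)-y(a)|\le\lambda(b-a)$. Let $y_\lambda$ be obtained from $y$ by linear interpolation over each component. It is a compactly supported Lipschitz function, and $|\dot y_\lambda|\le\lambda$ on $\{H>\lambda\}$. Thus \eqref{e-trunc} holds, and Lemma \ref{l-trunc} applies.
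\end{proof}

\subsection{A Hardy inequality}
Let $Y\subset X$ consist of $\partial X$ and of the points added to the expanding ends. Condition \eqref{E} says that $Y$ is empty, or $Y=\partial X$, or $Y$ is a single point. Put $\delta_Y=\operatorname{dist}(\cdot,Y)$, with $\delta_Y\equiv1$ if $Y=\varnothing$.

Let $v\in C^\infty(X)$ vanish on $\partial X$. Extend it by zero to a Lipschitz function on $\hX$, and put $G=\cM(|dv|)$. The Poincar\'e inequality on a chain of discs shrinking to $x$ gives the standard estimate
\begin{equation}\label{e-osc}
\La|v-v(x)|\Ra_B\lesssim r\,G(x)\qquad\text{for any disc $B\ni x$ of radius $r$.}
\end{equation}

\begin{lm}\label{l-hardy}
Assume \eqref{E}. Let $v\in C^\infty(X)$ vanish on $Y$, and if $Y=\varnothing$ let $\La v\Ra_X=0$. Then $G_1:=G+|v|/\delta_Y$ satisfies $\|G_1\|_{L^q(w_q)}\lesssim\|dv\|_q$.
\end{lm}

\begin{proof}
By (a) we have $\|G\|_{L^q(w_q)}\lesssim\|dv\|_q$. If $Y=\varnothing$, then $|v|\lesssim G$ by \eqref{e-osc}. If $Y=\partial X\ne\varnothing$, then $v$ vanishes on a fixed proportion of the disc $B(x,2\delta_Y(x))$, and \eqref{e-osc} gives $|v|\lesssim\delta_YG$.

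It remains to consider the case when $Y$ is the point added to an expanding end. Let $c_k$ be the average of $v$ over the part $\{s\ge k\}$ of this end, so that $c_k\to0$. By \eqref{e-osc} we have $|v-c_0|\lesssim G$ outside the end, and
$$
|v-c_k|\lesssim e^{-k}G\ \text{ on }Z_k,\qquad|c_k-c_{k+1}|\lesssim e^{-k}\inf_{Z_k}G .
$$
Since $\delta_Y\approx e^{-k}$ on $Z_k$, we only have to estimate the $\ell^q$ norm of the sequence $\beta_kc_k$, where
$$
\beta_k=e^kw_q(Z_k)^{1/q}\approx e^{(2/q-1)h(k)} .
$$
Put $a_j=w_q(Z_j)^{1/q}\inf_{Z_j}G$, so that $\sum a_j^q\le\int G^qw_q\,dA$. As the end is expanding and $q<2$, there is $c>0$ such that
$$
\beta_k|c_k|\lesssim\sum_{j\ge k}\frac{\beta_k}{\beta_j}\,a_j\lesssim\sum_{j\ge k}e^{-c(j-k)}a_j .
$$
Young's inequality completes the proof.
\end{proof}

\subsection{Why the two conditions are enough}
Assume \eqref{E}, and let $\omega$ be a smooth $1$-form with compact support in $M$. By duality it suffices to prove that $\|R^*\omega\|_q\lesssim\|\omega\|_q$.

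Write $\Pi\omega=dv$, where $v\in C^\infty(X)$ vanishes on $\partial X$. Then $R^*\omega=R^*dv$, and $\|dv\|_q\lesssim\|\omega\|_q$ by \eqref{e-Piq}. If $\partial X=\varnothing$ we are free to add a constant to $v$. So by \eqref{E} we may assume that $v$ satisfies the hypothesis of Lemma \ref{l-hardy}. The function $G_1$ from that lemma is bounded, and $\|G_1\|_{L^q(w_q)}\lesssim\|\omega\|_q$.

We split off the radial part of $v$ on each narrow end $E$. Let $\bar v(s)$ be the mean of $v$ over $Z_s$ with respect to $ds\,d\theta$. Fix a smooth function $\xi$ with $\xi=0$ for $s\le1$ and $\xi=1$ for $s\ge2$, and put $y_E=\xi\bar v$. The derivative $\bar v'(s)$ is the mean of $\partial_sv$ over $Z_s$. From this and \eqref{e-osc} we get, for all $x\in Z_s$,
$$
|\bar v'(s)|+|v(x)-\bar v(s)|\lesssim e^{-s}G(x),
$$
and hence
\begin{equation}\label{e-y}
|y_E'(s)|+|v(x)-y_E(s)|\lesssim e^{-s}G_1(x).
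\end{equation}
By Lemma \ref{l-rad}, \eqref{e-y} and \eqref{e-zone},
$$
\|R^*dy_E\|_q^q\lesssim\int_0^\infty\Bigl(\inf_{Z_s}G_1\Bigr)^qw_q(Z_s)\,ds\le\int_XG_1^qw_q\,dA .
$$

What is left is $v_0=v-\sum_Ey_E$, the sum being taken over the narrow ends. On a narrow end $\delta\approx e^{-s}$ and $|dy_E|\approx e^s|y_E'|$. Outside the narrow ends $v_0=v$ and $\delta\approx\delta_Y$. So by \eqref{e-y}
$$
|dv_0|+|v_0|/\delta\lesssim G_1\qquad\text{on }M,
$$
and Lemma \ref{l-whit} gives $\|R^*dv_0\|_q\lesssim\|G_1\|_{L^q(w_q)}$.

There are finitely many ends. Adding the estimates, we obtain $\|R^*\omega\|_q\lesssim\|\omega\|_q$. \hfill\qed

\end{document}
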